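\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\G{\Gamma}
\def\La{\Lambda}
\def\E{\mathcal E}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\m{\mathfrak m}
\def\e{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Grothendieck rigidity of special groups and decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{20E18, 20F65, 20F10}

\keywords{Profinite completions, Grothendieck pairs, special cube complexes, direct factors, decidability}

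\begin{abstract}
We prove that a homomorphism from a virtually compact special group to a finitely generated, residually finite group is an isomorphism whenever it induces an isomorphism of profinite completions. Thus Grothendieck's question has a positive answer when the source is a right-angled Artin group or a cubulated hyperbolic group. For finitely presented, residually finite sources, we prove that the answer is also positive when the target is a $C'(1/6)$ group or the fundamental group of a compact special square complex; this fails in dimension three. In both settings there is an algorithm that decides whether a homomorphism is an isomorphism.
\end{abstract}

\maketitle

Call a homomorphism $u:P\to G$ of finitely generated groups a \emph{profinite equivalence} if $\hat u:\hat P\to\hat G$ is an isomorphism. Equivalently, composition with $u$ is a bijection $\Hom(G,\Omega)\to\Hom(P,\Omega)$ for every finite group $\Omega$. Grothendieck \cite{groth} asked whether a profinite equivalence between finitely presented, residually finite groups has to be an isomorphism. Platonov and Tavgen' \cite{PT} found finitely generated counterexamples, and Bridson and Grunewald \cite{BG} found finitely presented ones. In \cite{direct}, Bridson used these methods to extend the examples of Nikolov and Segal \cite{NS} in which a subgroup is a direct factor profinitely but not discretely, and showed that the two situations cannot be told apart algorithmically.

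The larger group in \cite{PT} is a product of free groups, and in \cite{BG} it is a product of small cancellation groups. Such groups are \emph{virtually special}, by which we shall always mean that a subgroup of finite index is the fundamental group of a \emph{compact} non-positively curved cube complex that is special in the sense of Haglund and Wise \cite{HW}. The same is true in recent constructions such as \cite{FF}. The smaller group is a kernel or a fibre product. Our main result is that it can never be virtually special.

\begin{theorem}\label{t:left}
Let $u:P\to G$ be a profinite equivalence.
\begin{enumerate}
\item Every homomorphism from $P$ to a virtually special group factors uniquely through $u$.
\item If $P$ is virtually special and $G$ is residually finite, then $u$ is an isomorphism.
\end{enumerate}
\end{theorem}

In the language of Jaikin-Zapirain and Lubotzky \cite{JL}, part (2) says that virtually special groups are \emph{left Grothendieck rigid}. Their paper is the closest earlier work. It establishes left rigidity for free groups, surface groups and various other lattices. Theorem \ref{t:left} applies to all right-angled Artin and Coxeter groups and, by Agol's theorem \cite{agol}, to all hyperbolic groups that act properly and cocompactly on CAT(0) cube complexes.

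Rigidity on the right, where $G$ is prescribed, is known for 3-manifold groups \cite{LR,sun} and for ascending HNN extensions of free groups \cite{JL}. It fails for small cancellation groups, since the kernels in \cite[Theorem 1.1]{direct} are finitely generated counterexamples. We shall prove that these groups contain no counterexample to the question as Grothendieck posed it.

\begin{theorem}\label{t:right}
Let $\La$ be a finitely presented $C'(1/6)$ group, or a group that is virtually the fundamental group of a compact special square complex. Let $G$ be a finitely generated subgroup of $\La$. If $P$ is finitely presented and residually finite, then every profinite equivalence $P\to G$ is an isomorphism.
\end{theorem}

For a product of two free groups this follows from \cite{BW1}. A more general statement is given in Theorem \ref{t:precise}, and Example \ref{ex:three} shows that squares cannot be replaced by 3-cubes.

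\smallskip

The last part of the paper returns to direct factors and decision problems. For inclusions of finitely presented, residually finite groups, one cannot decide which are profinite equivalences \cite{BW2}; and among those that are, one cannot decide when the two groups are isomorphic \cite{PFdecide}. The preceding theorems lead to a positive result.

\begin{theorem}\label{t:algo}
There is an algorithm that takes as input finite presentations of residually finite groups $P$ and $G$, together with a homomorphism $u:P\to G$, and decides whether $u$ is an isomorphism, provided that $P$ is virtually special or $G$ is as in Theorem \ref{t:right}.
\end{theorem}

Grothendieck proved that a linear representation of $P$, over any commutative ring, extends across a profinite equivalence. The difficulty is that the extension may have a larger image. We deal with this by showing that the amalgam ${\rm O}(n+1)\ast_{{\rm O}(n)}({\rm O}(n)\times\Z/2)$ is a subgroup of $\GL_{n+2}(\R[s])$ defined by polynomial equations. Homomorphisms to it therefore extend, and the tree on which it acts supplies retractions that remove the unwanted part of the image.

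\section{Extending Homomorphisms}

Let $\E$ be the class of groups $\La$, not necessarily finitely generated, such that composition with $u$ is a bijection $\Hom(G,\La)\to\Hom(P,\La)$ for every profinite equivalence $u:P\to G$. We have to show that $\E$ contains the virtually special groups.

We say that a subgroup is \emph{closed} if it is an intersection of subgroups of finite index, and \emph{dense} if it lies in no proper subgroup of finite index. A \emph{virtual retract} is a retract of a subgroup of finite index. An \emph{orthogonal representation} is a linear action by isometries on a non-zero, finite-dimensional, real inner product space.

\subsection{The Basic Construction}

Given a set $X$, let $W(X)$ be the free product of groups $\<\tau_x\>$ of order $2$ indexed by $x\in X$. If $\La$ acts on $X$ then it acts on $W(X)$ by permuting the $\tau_x$. When $X=\La/K$, a comparison of presentations gives
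\begin{equation}\label{e:amalgam}
W(X)\rtimes\La\ \cong\ \La\ast_K(K\times\Z/2).
\end{equation}

\begin{theorem}\label{t:basic}
Let $\La\in\E$ be a countable group with a faithful orthogonal representation. Let $X$ be a $\La$-set with finitely many orbits whose point stabilisers are virtual retracts of $\La$. Then $W(X)\rtimes\La$ belongs to $\E$ and has a faithful orthogonal representation.
\end{theorem}

The proof has two ingredients. The first is Grothendieck's theorem on representations \cite{groth}. We include a proof using representation schemes; compare \cite{JL}.

\begin{proposition}\label{p:linear}
$\GL_n(R)\in\E$ for every commutative ring $R$.
\end{proposition}

\begin{proof}
Let $u:P\to G$ be a profinite equivalence. The functors $\Hom(P,\GL_n(-))$ and $\Hom(G,\GL_n(-))$ are represented by finitely generated commutative rings $\cO_P$ and $\cO_G$. The map $\theta:\cO_P\to\cO_G$ induced by $u$ has the property that every homomorphism from $\cO_P$ to a finite ring factors uniquely through it. We must show that $\theta$ is an isomorphism. Recall that finitely generated commutative rings are residually finite and have finite residue fields.

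Let $\m$ be a maximal ideal of $\cO_P$, let $k\ge1$, and put $R_0=\cO_P/\m^k$ and $R_1=\cO_G/\m^k\cO_G$. There is exactly one $R_0$-algebra map from $R_1$ to each finite $R_0$-algebra. In particular there is such a map $R_1\to R_0$, and every map from $R_1$ to a finite ring factors through it. Since $R_1$ is residually finite, $R_0\to R_1$ is an isomorphism.

It follows that $\Spec\cO_G\to\Spec\cO_P$ is bijective on closed points and induces isomorphisms of their completed local rings, so it is \'etale \cite[17.6.3]{EGA}. It is also a monomorphism: two maps from $\cO_G$ to a ring that agree on $\cO_P$ take values in a finitely generated subring, and they agree in all of its finite quotients. An \'etale monomorphism is an open immersion \cite[17.9.1]{EGA}, and this one is onto because its image contains every closed point.
\end{proof}

\begin{lemma}\label{l:closure}
\mbox{}
\begin{enumerate}
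\item $\E$ is closed under direct products, fibre products, equalisers and retracts.
\item If $\La\in\E$ acts linearly on $R^n$, where $R$ is a commutative ring, then the stabiliser of each vector is in $\E$.
\item Closed subgroups of groups in $\E$ are in $\E$.
\item If a subgroup of finite index in $\La$ belongs to $\E$, then so does $\La$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functors $\Hom(P,-)$ and $\Hom(G,-)$ preserve limits and retracts, which gives (1). For (2), the stabiliser of $v$ under $\rho:\La\to\GL_n(R)$ is the equaliser of the two homomorphisms
$$
\lambda\mapsto\begin{pmatrix}\rho(\lambda)&0\\0&1\end{pmatrix}
\quad\text{and}\quad
\lambda\mapsto\begin{pmatrix}\rho(\lambda)&\rho(\lambda)v-v\\0&1\end{pmatrix}.
$$
Item (3) holds because $u(P)$ is dense in $G$, so that a homomorphism taking $u(P)$ into a closed subgroup takes $G$ there too.

For (4), we may assume by (3) that the given subgroup $\La_0$ is normal. Let $f:P\to\La$. The induced map $P\to\La/\La_0$ factors uniquely through a map $G\to\La/\La_0$. Let $P_0$ and $G_0$ be the kernels of these maps. Then $G=G_0\,u(P)$ and $P_0=u^{-1}(G_0)$, and $P_0\to G_0$ is a profinite equivalence. So $f|_{P_0}$ factors through a unique $f_0:G_0\to\La_0$. By uniqueness,
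$$
f_0\big(u(p)\,g\,u(p)^{-1}\big)=f(p)f_0(g)f(p)^{-1}\qquad(p\in P,\ g\in G_0).
$$
Hence $g\,u(p)\mapsto f_0(g)f(p)$ is a well-defined homomorphism $G\to\La$ through which $f$ factors. Any such homomorphism induces the given map to $\La/\La_0$, so it restricts to $f_0$ and equals this one.
\end{proof}

\subsection{Polynomial Isometries}

The second ingredient is an analogue for orthogonal groups of Nagao's decomposition of $\GL_2(k[s])$ as an amalgam (see \cite{nagao} and \cite[II.1.6]{serre}). Representing an amalgam with the aid of an indeterminate is a familiar device \cite{shalen}; here it is essential to identify the image exactly.

Let $V$ be a finite-dimensional real inner product space with unit sphere $S$. Fix $e\in S$, let $U=e^\perp$, let $E={\rm O}(V)$, and let $D\subset E$ be the stabiliser of $e$. Consider the free $\R[s]$-module
$$
L=V[s]\oplus\R[s]\,\xi,
$$
equipped with the symmetric bilinear form $b$ that extends the inner product on $V$ and satisfies
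$$
b(V,\xi)=0,\qquad b(\xi,\xi)=1-s^2.
$$
The group $E$ acts on $L$ by isometries, fixing $\xi$. The vector $e'=se+\xi$ is orthogonal to $U$ and has $b(e',e')=1$, and $L$ is spanned by $U$, $e$ and $e'$. Thus there is an isometric involution $\tau$ that fixes $U$ pointwise and interchanges $e$ and $e'$. It commutes with $D$, and $\tau\xi=(1-s^2)e-s\xi$. So $E$ and $\tau$ both lie in the group
$$
\Pi=\{\,g\in\GL(L)\mid g\text{ preserves }b\text{ and }g\xi\equiv\xi\bmod (s+1)L\,\}.
$$

\begin{theorem}\label{t:poly}
The natural map $E\ast_D(D\times\<\tau\>)\to\Pi$ is an isomorphism.
\end{theorem}

We shall study the action on $\Sigma=\{v\in L\mid b(v,v)=1-s^2\}$. If $v=y+\beta\xi\in\Sigma$, with $y\in V[s]$ and $\beta\in\R[s]$, then
\begin{equation}\label{e:norm}
\<y,y\>=(s^2-1)(\beta^2-1).
\end{equation}
The left side is non-negative for real $s$, so $\beta\neq0$. Define the \emph{height} of $v$ to be $h(v)=\deg\beta$.

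If $h(v)=0$, then \eqref{e:norm} shows that $y$ has degree at most $1$ and vanishes at $s=\pm1$. Hence $y=0$ and $v=\pm\xi$. In this case put $\nu(v)=0$.

If $h(v)=d\ge1$, then \eqref{e:norm} shows that $y$ has degree $d+1$ and that the leading coefficients of $y$ and $\beta$ satisfy $|y_{d+1}|=|\beta_d|$. In this case put $\nu(v)=y_{d+1}/\beta_d\in S$.

Note that $h(av)=h(v)$ and $\nu(av)=a\nu(v)$ for all $a\in E$.

\begin{lemma}\label{l:height}
Let $v\in\Sigma$.
\begin{enumerate}
\item If $\nu(v)\ne e$, then $h(\tau v)=h(v)+1$ and $\nu(\tau v)=e$.
\item If $\nu(v)=e$, then $h(\tau v)<h(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=h(v)$. Write $v=z+\eta e+\beta\xi$ with $z\in U[s]$, and put $\alpha=\eta-s\beta$. Then $v=z+\alpha e+\beta e'$, so
$$
\tau v=z+(\beta+s\alpha)e+\alpha\xi
\quad\text{and}\quad
\<z,z\>+\alpha^2+\beta^2+2s\alpha\beta=1-s^2 .
$$
In particular $h(\tau v)=\deg\alpha\le d+1$. The coefficient of $s^{d+1}$ in $\alpha$ is $\beta_d(\<\nu(v),e\>-1)$.

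If $\nu(v)\neq e$, this coefficient is non-zero and $h(\tau v)=d+1$. Moreover $\beta+s\alpha$ has degree $d+2$ and the same leading coefficient as $\alpha$. So the unit vector $\nu(\tau v)$ has inner product $1$ with $e$, and hence equals $e$.

If $\nu(v)=e$, then $d\ge1$ and both $z$ and $\alpha$ have degree at most $d$. Were $\deg\alpha$ equal to $d$, the left side of the second displayed equation would have degree $2d+1>2$. Thus $\deg\alpha<d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poly}]
The subgroup $E$ acts faithfully on $L$. Each element of the amalgam outside $E$ can be written as $a_k\tau a_{k-1}\cdots a_1\tau a_0$, where $k\ge1$, all $a_i\in E$, and $a_i\notin D$ for $0<i<k$. By Lemma \ref{l:height}(1) and induction, it sends $\xi$ to a vector of height $k$. This proves injectivity.

Now let $g\in\Pi$. If $v\in\Sigma$ has positive height, then there is $a\in E$ with $a\nu(v)=e$, and $h(\tau av)<h(v)$ by Lemma \ref{l:height}(2). Applying this repeatedly, starting from $g\xi$, we find $w\in\<E,\tau\>$ with $wg\xi=\pm\xi$. The sign is positive because $wg\in\Pi$. So $wg$ restricts to an isometry of $\xi^\perp=V[s]$. With respect to an orthonormal basis of $V$, its entries are polynomials that are bounded on $\R$, hence constant. Therefore $wg\in E$.
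\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basic}]
Let $\sigma:\La\to{\rm O}(n)$ be faithful. We first show that every virtual retract $K$ of $\La$ is the stabiliser of a unit vector in an orthogonal representation. Let $r:\La_0\to K$ be a retraction, with $\La_0$ of finite index. The formula
$$
\lambda\cdot A=\sigma(\lambda)\,A\,\sigma(r(\lambda))^{-1}
$$
defines an orthogonal representation of $\La_0$ on the space of $n\times n$ matrices. The stabiliser of the identity matrix is $\{\lambda\mid r(\lambda)=\lambda\}=K$. In the induced representation of $\La$, the corresponding vector still has stabiliser $K$.

Let $V$ be the direct sum of $\sigma$ and one such representation for each orbit in $X$. We may regard $\La$ as a subgroup of $E={\rm O}(V)$ and $X$ as a $\La$-invariant subset of the unit sphere $S=E/D$.

The group $\Pi$ is obtained from $\GL(L)$ by passing to the stabiliser of $b\in(L\otimes L)^*$ and then to the stabiliser of the image of $\xi$ in $L/(s+1)L$. So $\Pi\in\E$, by Proposition \ref{p:linear} and Lemma \ref{l:closure}(2). By Theorem \ref{t:poly} and \eqref{e:amalgam}, $\Pi\cong W(S)\rtimes E$. Its retract $E$ lies in $\E$, and hence so does the fibre product
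$$
\Pi\times_E\La=W(S)\rtimes\La .
$$
Killing $\tau_x$ for all $x\in S\smallsetminus X$ defines a retraction of this group onto $W(X)\rtimes\La$. Thus $W(X)\rtimes\La\in\E$.

Finally, $W(X)\rtimes\La$ is a countable subgroup of $\Pi$, and a non-trivial element of $\Pi$ specialises to the identity for only finitely many real values of $s$. So specialisation at a suitable $s\in(-1,1)$ is faithful on this subgroup, and for such $s$ the form $b$ is positive definite.
\end{proof}

\subsection{The Proof of Theorem \ref{t:left}}\label{ss:left}

We claim that every finitely generated right-angled Coxeter group $C$ lies in $\E$ and has a faithful orthogonal representation. (The existence of such representations was observed by Agol.) The claim is clear for the trivial group, and we induct on the number of standard generators. Choose a generator $t$. Let $C_0$ be the subgroup generated by the other generators, and let $K\subset C_0$ be generated by those that commute with $t$. Then $K$ is a retract of $C_0$ and $C=C_0\ast_K(K\times\<t\>)$. So the claim follows from \eqref{e:amalgam} and Theorem \ref{t:basic}.

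Haglund and Wise \cite{HW} prove that the fundamental group of a compact special cube complex is a virtual retract of a finitely generated right-angled Artin group. Davis and Januszkiewicz \cite{DJ} prove that the latter is a subgroup of finite index in a right-angled Coxeter group. By Lemma \ref{l:closure}, every virtually special group therefore lies in $\E$. This is (1).

For (2), apply (1) to the identity map of $P$ to obtain $r:G\to P$ with $ru={\rm id}_P$. Then $ur$ and ${\rm id}_G$ agree on the dense subgroup $u(P)$, so they agree in every finite quotient of $G$. As $G$ is residually finite, $ur={\rm id}_G$.
\hfill$\square$

\subsection{Examples}

The proof of (2) used only that $P\in\E$, so every finitely generated group in $\E$ is left Grothendieck rigid.

\begin{example}
By \cite{agol,wise1,wise2}, the virtually special groups include the finitely presented $C'(1/6)$ groups, one-relator groups with torsion, limit groups, and fundamental groups of hyperbolic 3-manifolds of finite volume. In particular, every profinite equivalence between two groups on this list is an isomorphism.
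\end{example}

\begin{example}
Lemma \ref{l:closure}(3) takes us beyond groups with finite classifying spaces. The Bestvina--Brady groups are closed subgroups of right-angled Artin groups, so they lie in $\E$. So does every finitely presented residually free group, since it embeds in a product of finitely many limit groups and is closed there \cite{BW1}.
\end{example}

\begin{example}
Finitely generated profinite groups are Hopfian, so an endomorphism of a finitely generated group that has dense image is a profinite equivalence. It follows that such an endomorphism of a virtually special group is an automorphism.
\end{example}

\section{Finitely presented subgroups in dimension two}

Theorem \ref{t:basic} allows us to extend splittings of $P$ to splittings of $G$. We use this to prove the following form of Theorem \ref{t:right}.

\begin{theorem}\label{t:precise}
Let $Y$ be a compact special cube complex and let $\La=\pi_1Y$. Assume that for each hyperplane $H$ of $Y$, every finitely generated subgroup of $\pi_1H$ is a virtual retract of $\pi_1H$. Let $P\subset G\subset\La$, with $P$ finitely presented and $G$ finitely generated. If $P\hookrightarrow G$ is a profinite equivalence, then $P=G$.
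\end{theorem}

We need two facts about actions on trees. The first comes from Dunwoody's theory of tracks \cite{dunwoody}. If a finitely presented group $P$ acts without inversions on a tree $T$, then it acts without inversions, and with finite quotient, on a tree $T'$ such that
\begin{itemize}
\item each vertex stabiliser of $T'$ fixes a vertex of $T$, and
\item each edge stabiliser of $T'$ is finitely generated and fixes an edge of $T$.
\end{itemize}
(One maps a Cayley 2-complex equivariantly to $T$, and $T'$ is dual to the preimage of the midpoints of the edges.) The second fact is the following lemma, in which inversions are allowed and stabilisers are setwise.

\begin{lemma}\label{l:tree}
Let $G$ act on a tree with closed edge stabilisers, let $P\subset G$ be dense, and let $T'$ be a non-empty $P$-invariant subtree. Then the union $GT'$ of the translates of $T'$ is connected. In particular, if $P$ fixes a vertex then so does $G$.
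\end{lemma}

\begin{proof}
Fix a vertex $o\in T'$, and let $Z$ be a $G$-orbit of edges that contains no edge of $T'$. Let $c(g)\in\F_2[Z]$ be the sum of the edges of $Z$ that lie on the geodesic $[o,go]$. This is a cocycle that vanishes on $P$.

If $M\subset G$ is a normal subgroup of finite index, then $\F_2[M\backslash Z]$ is a finite $G$-module. The set of $g$ for which $c(g)$ maps to zero in this module is a subgroup of finite index containing $P$, so it is all of $G$. Since edge stabilisers are closed, any finite subset of $Z$ injects into $M\backslash Z$ for some $M$. Hence $c=0$. Thus every edge of $[o,go]$ lies in $GT'$, for all $g\in G$.
\end{proof}

\subsection{The Proof of Theorem \ref{t:precise}}

By subsection \ref{ss:left}, $\La$ lies in $\E$ and has a faithful orthogonal representation. Each hyperplane $H$ of $Y$ is embedded and 2-sided, so it determines an action of $\La$ without inversions on a tree $T_H$. The edge stabilisers are the conjugates of $\pi_1H$. These are virtual retracts of $\La$, by the canonical completion and retraction of \cite[Section 6]{HW}, and in particular they are closed. Our hypothesis implies that each of their finitely generated subgroups is also a virtual retract of $\La$, and hence is finitely presented.

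We induct on the number of trees $T_H$ in which $G$ does not fix a vertex. The distance between two vertices in the 1-skeleton of the universal cover of $Y$ is the sum of the distances between their images in the trees $T_H$. So if this number is zero, then $G$ has bounded orbits, $G$ is finite, and $P=G$.

Otherwise, choose a tree $T=T_H$ in which $G$ fixes no vertex, and let $T'$ be the $P$-tree provided by Dunwoody's construction. Its edge stabilisers are virtual retracts of $\La$.

\smallskip
\noindent{\em Step 1: extending the action.}
Let $X'$ be the set of unoriented edges of $T'$, and let $X=\La\times_PX'$ be the induced $\La$-set. We regard $X'$ as a subset of $X$, and note that
\begin{equation}\label{e:induced}
\text{if }\lambda\in\La\text{ and }\lambda X'\cap X'\neq\emptyset,\text{ then }\lambda\in P.
\end{equation}
By Theorem \ref{t:basic}, the group $\La^+=W(X)\rtimes\La$ lies in $\E$. It is finitely generated and linear, hence residually finite.

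For vertices $x,y\in T'$, let $w(x,y)=\tau_{\e_1}\cdots\tau_{\e_k}$, where $\e_1,\dots,\e_k$ are the successive edges of $[x,y]$. Then $w(x,y)w(y,z)=w(x,z)$. So if we fix a vertex $o$, the formula
$$
f(p)=w(o,po)\,p
$$
defines a homomorphism $f:P\to\La^+$. Since $\La^+\in\E$, it extends to $\tilde f:G\to\La^+$. Since $\La\in\E$, the composition of $\tilde f$ with the projection $\La^+\to\La$ is the inclusion of $G$.

Let $\cT$ be the Cayley tree of $W(X)$. Its vertex set is $W(X)$, and it has an edge labelled $x$ joining $w$ to $w\tau_x$. The group $\La^+$ acts on $\cT$, with $W(X)$ acting by left multiplication and $\La$ by conjugation. The stabiliser of the edge just described is the centraliser of $w\tau_xw^{-1}$, which is closed because $\La^+$ is residually finite. Thus $G$ acts on $\cT$, via $\tilde f$, with closed edge stabilisers, and $g\in G$ sends edges labelled $x$ to edges labelled $gx$.

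The map $y\mapsto w(o,y)$ embeds $T'$ in $\cT$. It is $P$-equivariant and takes each edge $\e$ to an edge labelled $\e$. By Lemma \ref{l:tree}, $T''=GT'$ is a subtree of $\cT$.

\smallskip
\noindent{\em Step 2: comparing the splittings.}
By \eqref{e:induced}, an element of $G$ that takes an edge of $T'$ to an edge of $T'$ belongs to $P$. Consequently $G$ acts on $T''$ without inversions, each edge of $T'$ has the same stabiliser in $G$ as in $P$, and the map of finite graphs
$$
P\backslash T'\longrightarrow G\backslash T''
$$
is bijective on edges. It is surjective on vertices.

The natural epimorphism $G\to H_1(G\backslash T'';\F_2)$ remains onto when restricted to the dense subgroup $P$, and this restriction factors through $H_1(P\backslash T';\F_2)$. So the first Betti number of $G\backslash T''$ is at most that of $P\backslash T'$. Comparing Euler characteristics, we see that the map of graphs is an isomorphism.

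Thus $P$ and $G$ are the fundamental groups of two finite graphs of groups with the same underlying graph, the same edge groups and the same stable letters, and with vertex groups $P_j\subset G_j$. As the edge groups are finitely presented, each $P_j$ is finitely presented and each $G_j$ is finitely generated.

\smallskip
\noindent{\em Step 3: each $P_j\hookrightarrow G_j$ is a profinite equivalence.}
Let $N_j\subset G_j$ be normal subgroups of finite index. Because the edge groups are virtual retracts of $\La$, there is a normal subgroup $M\subset\La$ of finite index such that $K\cap M\subset N_j$ whenever $K\subset G_j$ is the image of an edge group. The quotients $G_j^*=G_j/(N_j\cap M)$ and $K/(K\cap M)$ form a graph of finite groups. Its fundamental group $G^*$ is a virtually free quotient of $G$.

Finitely generated subgroups of $G^*$ are closed, by M.~Hall's theorem, so $P$ maps onto $G^*$. On the other hand, the image of $P$ is described by the graph of groups obtained by replacing each $G_j^*$ with the image $P_j^*$ of $P_j$, leaving the edge groups unchanged. Reduced words in this smaller graph of groups remain reduced in the larger one, so the image of $P$ meets $G_j^*$ in $P_j^*$. Hence $P_j^*=G_j^*$. Since the $N_j$ were arbitrary, $\hat P_j\to\hat G_j$ is surjective.

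Now make the same construction for $P$, starting with normal subgroups of finite index in the $P_j$. The resulting virtually free group has a finite quotient in which all of its vertex groups inject, so $\hat P_j\to\hat P$ is injective. As $\hat P\to\hat G$ is injective, so is $\hat P_j\to\hat G_j$.

\smallskip
To finish, recall that $P_j$ fixes a vertex of $T$. By Step 3 and Lemma \ref{l:tree}, so does $G_j$. It also fixes a vertex in every tree in which $G$ does. By induction $P_j=G_j$ for all $j$, and therefore $P=G$.
\hfill$\square$

\subsection{The Proof of Theorem \ref{t:right}}

Since $P$ is residually finite, the profinite equivalence is injective and we may assume that $P\subset G$.

The group $\La$ has a subgroup of finite index $\La_0=\pi_1Y$, where $Y$ is a compact special cube complex whose hyperplanes have free fundamental groups. For square complexes this is clear, as the hyperplanes are graphs. For $C'(1/6)$ groups, Wise \cite{wise1} constructs a proper cocompact action on a CAT(0) cube complex in which each hyperplane stabiliser acts properly on a tree (the corresponding wall in the Cayley complex). By \cite{agol}, a torsion-free subgroup of finite index has special quotient.

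Finitely generated subgroups of free groups are virtual retracts, again by M.~Hall's theorem. So Theorem \ref{t:precise} applies to the profinite equivalence $P\cap\La_0\hookrightarrow G\cap\La_0$, and shows that $P$ has finite index in $G$. Being dense, it equals $G$.
\hfill$\square$

\medskip

The following variation on \cite{BG} shows that the restriction on dimension is sharp.

\begin{example}\label{ex:three}
Let $J$ be Higman's 4-generator group. It is infinite and acyclic, has a finite classifying space, and has no non-trivial finite quotients. The Rips construction of \cite[Section 10]{HW} gives an exact sequence $1\to N\to\G\to J\to1$ in which $N$ is finitely generated and $\G$ is the fundamental group of a compact, virtually special square complex. By \cite[Lemma 1.2]{direct}, $N\hookrightarrow\G$ is a profinite equivalence.

Let $F$ be a free group of rank $4$ mapping onto $J$, and let $P\subset\G\times F$ be the fibre product over $J$. It is finitely presented, by the asymmetric 1-2-3 Theorem \cite{BHMS}. Lifting $F\to J$ to $\G$ identifies the pair $P\subset\G\times F$ with $N\rtimes F\subset\G\rtimes F$, and both groups have profinite completion $\hat\G\rtimes\hat F$. Thus $P\hookrightarrow\G\times F$ is a profinite equivalence that is not onto, and $\G\times F$ is virtually the fundamental group of a compact special cube complex of dimension $3$.

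Since $P$ is virtually the fundamental group of a non-compact special cube complex, this example also shows that compactness is needed in Theorem \ref{t:left}.
\end{example}

\section{Direct factors and the recognition problem}

\subsection{Direct Factors}

For a subgroup $A$ of a residually finite group $G$, write $\overline A$ for its closure in $\hat G$. The undecidability theorem of \cite{direct} is proved with subgroups $A,B\subset G$ such that $\hat A\to\overline A$ is an isomorphism and $\hat G=\overline A\times\overline B$. In those examples $G=\G\times B$, where $\G$ is a small cancellation group, and $A\subset\G$ is finitely generated. The next result shows that the pathology depends on the poor behaviour of $A$.

\begin{corollary}\label{c:direct}
Let $G$ be finitely generated and residually finite. Let $A,B\subset G$ be subgroups such that $\hat A\to\overline A$ is an isomorphism and $\hat G=\overline A\times\overline B$, and put $N=G\cap\overline B$. Suppose either that $A$ is virtually special, or that $A$ is finitely presented and $G/N$ embeds in a group $\La$ as in Theorem \ref{t:right}. Then $G=A\times N$.
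\end{corollary}

\begin{proof}
We have $\overline N=\overline B$, so $G/N$ is residually finite with profinite completion $\hat G/\overline B\cong\hat A$. Thus $A\to G/N$ is a profinite equivalence. By Theorem \ref{t:left} or Theorem \ref{t:right}, it is an isomorphism. Hence $G=AN$ and $A\cap N=1$, and $A$ commutes with $N$ because $\overline A$ commutes with $\overline B$.
\end{proof}

\subsection{The Proof of Theorem \ref{t:algo}}

The homomorphism $u$ is specified by words representing the images of the generators. We run two searches in parallel.

The first enumerates all assignments of words in the generators of $P$ to the generators of $G$, together with all consequences of the defining relations of the two groups. It halts when it has verified that some assignment defines a homomorphism inverse to $u$. So it halts if and only if $u$ is an isomorphism.

The second enumerates the finite groups $\Omega$ and computes the map of finite sets $\Hom(G,\Omega)\to\Hom(P,\Omega)$. It halts when it finds one that is not bijective. So it halts if and only if $u$ is not a profinite equivalence.

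By Theorems \ref{t:left} and \ref{t:right}, exactly one of the searches halts.
\hfill$\square$

\medskip

The algorithm requires no certificate of specialness, and it decides at the same time whether $\hat u$ is an isomorphism. By contrast, there is no algorithm to decide whether a homomorphism between right-angled Artin groups is \emph{surjective}, since the generation problem for a product of two free groups is unsolvable \cite{miller}.

All of our results concern isomorphisms of profinite completions that are induced by homomorphisms. They leave open whether there is a non-trivial profinite equivalence between residually finite hyperbolic groups. They do show that in any such example the smaller group would not be cocompactly cubulated, and the larger one would not satisfy $C'(1/6)$.

\end{document}
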